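\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\Pol}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

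\title{Turing's Theorem for Finite Quantum Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact group can be approximated by finite quantum groups if and only if its identity component is abelian. This extends Turing's theorem on finite approximations of Lie groups to finite dimensional Hopf C*-algebras and, at the level of fusion rules, to all weakly integral fusion categories. We also obtain obstructions which do not depend on the dimension, and we show that spheres of dimension at least two are not limits of homogeneous spaces of finite quantum groups.
\end{abstract}

\maketitle

\section{Introduction}

Noncommutative algebras provide finite models for many spaces which have no satisfactory classical ones. The two-sphere is the best known example. It is not a Gromov--Hausdorff limit of finite homogeneous metric spaces, as Gelander showed \cite{Gelander}, yet Rieffel proved that it is a limit of matrix algebras on which the rotation group acts ergodically \cite{Rieffel}. In Rieffel's models the space has become finite, while its symmetry group is still continuous. This raises the question of whether the group can be made finite as well. The natural candidates are the finite quantum groups, that is, the finite dimensional Hopf C*-algebras. Is there a fuzzy $SU(2)$, or a fuzzy $SU(3)$, which keeps its coproduct?

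The classical form of this question was answered by Turing in 1938: a compact connected Lie group which can be approximated by finite groups is abelian \cite{Turing}. In this paper we answer the quantum form, for every compact group. We prove that a compact group is a limit of finite quantum groups exactly when its identity component is abelian, in which case it is already a limit of finite groups. The negative half holds even if the errors are only required to be small in mean square. In fact it holds for fusion rules alone, and for all weakly integral fusion categories. These include the representation categories of all semisimple complex Hopf and quasi-Hopf algebras.

Turing's theorem has been extended in several directions. Kazhdan \cite{Kazhdan} showed that approximate unitary representations of amenable groups are close to true ones. Alekseev, Glebskii and Gordon \cite{AGG} proved this for homomorphisms into compact Lie groups, and brought Hopf algebras into the approximation problem. Finite semigroups approximate no more groups than finite groups do \cite{GG}, whereas finite quasigroups approximate every unimodular group \cite{GGR}. Pillay \cite{Pillay} proved that definable compactifications of pseudofinite groups have an abelian identity component, and Nikolov, Schneider and Thom \cite{NST} removed the definability assumption; see \cite{CHP} for a recent account. On the quantum side, the closest result known to us is the theorem of Nichols and Richmond \cite{NR} on Hopf algebras with a simple comodule of dimension two. It accounts for $SU(2)$, by an analysis of fusion rules which is special to that dimension.

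The proofs of Turing's theorem and of its extensions rest on Jordan's theorem, on estimates for commutators of elements close to the identity, or on the classification of finite simple groups. A finite quantum group need not have any points besides the identity, so these tools are not available. Moreover, a soft argument cannot succeed: the fusion rules of $SU(2)$ \emph{are} a limit of those of unitary fusion categories, namely the Verlinde categories of increasing level. A proof has to detect that the dimensions in these categories are irrational.

Our proof is accordingly arithmetic. We first correct approximate corepresentations into true ones, which reduces the problem to fusion rules. In a weakly integral fusion category, the class equation makes the spectral measures of the Grothendieck ring invariant under the absolute Galois group of $\Q$. From an approximation of a compact Lie group we then build Galois invariant measures, carried by algebraic integers, which converge to the eigenvalue distribution of the adjoint representation. Bilu's equidistribution theorem \cite{Bilu} forces the continuous part of this distribution to be uniform on the circle, and a computation with root spaces shows that it is not. For finite groups, this is a proof of Turing's theorem which does not use Jordan's.

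The same Galois symmetry gives obstructions which are uniform in the group. We show that, for $n\geq 3$, no object of a weakly integral fusion category has the first eight even moments of the defining representation of $U(n)$. In particular, no finite subgroup of $U(n)$ is a unitary $8$-design. For finite groups the sharper bound $4$ is known \cite{GT,BNRT}, but its proof uses the classification of finite simple groups, which ours does not.

Section 2 defines approximations by finite quantum groups and constructs them when the identity component is abelian. Section 3 passes from approximations to fusion rules, and Section 4 contains the number theory. The main result, Theorem (\ref{main}), is proved in Section 5. The last section treats the uniform obstructions and the spheres.

\section{Finite Quantum Approximations}

We begin with the objects to be compared. We refer to \cite{NT} for the basic facts on quantum groups recalled here.

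\begin{notation}
Compact groups are Hausdorff and carry their Haar probability measure. The identity component of $G$ is $G_0$. We write $\Pol(G)$ for the *-algebra of matrix coefficients of finite dimensional representations of $G$, with the coproduct $\Delta f(g,g')=f(gg')$. The ring of virtual characters is $R(G)\subseteq\Pol(G)$.
\end{notation}

\begin{definition}
A \emph{finite quantum group} is a finite dimensional C*-algebra $A$ with a Hopf *-algebra structure. A \emph{corepresentation} of $A$ is a unitary $u\in M_d\otimes A$ such that $(\id\otimes\Delta)u=u_{12}u_{13}$. Its \emph{character} is $(\Tr\otimes\id)u$.
\end{definition}

A finite quantum group has a Haar state $h$, which is a faithful trace satisfying $(h\otimes\id)\Delta=(\id\otimes h)\Delta=h(\cdot)1$. Its antipode is a *-preserving anti-automorphism which preserves $h$ and sends the entry $u_{jk}$ of a corepresentation to $u_{kj}^*$. The characters of the irreducible corepresentations are orthonormal for $h$.

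\begin{convention}
We write $\|\cdot\|_\infty$ for a C*-norm, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the norms defined by $h$ on $A$, or by $h\otimes h$ on $A\otimes A$. For rectangular matrices over these algebras, the matrix factor carries the unnormalized trace.
\end{convention}

The following definition is meant to ask as little as possible.

\begin{definition}\label{approx-def}
Let $G$ be a compact group and $p\in\{2,\infty\}$. A \emph{$p$-approximation} of $G$ is a net of finite quantum groups $A_i$, with unital *-preserving linear maps $\varphi_i:\Pol(G)\to A_i$, such that for all $f,f'\in\Pol(G)$:
\begin{enumerate}
\item $\lim_i\|\varphi_i(ff')-\varphi_i(f)\varphi_i(f')\|_p=0$,
\item $\lim_i\|\Delta\varphi_i(f)-(\varphi_i\otimes\varphi_i)\Delta f\|_p=0$,
\item $\liminf_i\|\varphi_i(f)\|_p>0$ if $f\neq0$.
\end{enumerate}
\end{definition}

No positivity is required of $\varphi_i$, and nothing is assumed about the fusion rules of $A_i$. Turing's notion is a special case.

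\begin{example}\label{turing-ex}
Say that $G$ is \emph{approximable by finite groups} if, for every neighborhood $U$ of the identity, there are a finite group $H$ and a map $j:H\to G$ such that $j(H)U=G$ and $j(xy)\in j(x)j(y)U$ for all $x,y\in H$. By uniform continuity, the maps $f\mapsto f\circ j\in C(H)$, indexed by $U$, then form an $\infty$-approximation of $G$.
\end{example}

Approximations automatically respect the Haar measure.

\begin{lemma}\label{haar-lem}
If $(A_i,\varphi_i)$ is a $p$-approximation of $G$, then $h(\varphi_i(f))\to\int_G f$ for all $f\in\Pol(G)$. In particular, every $\infty$-approximation is a $2$-approximation.
\end{lemma}

\begin{proof}
Let $\pi\in M_d\otimes\Pol(G)$ be a nontrivial irreducible unitary representation. Set $u_i=(\id\otimes\varphi_i)\pi$ and $P_i=(\id\otimes h)u_i\in M_d$. Conditions (1) and (2) give:
\begin{equation}\label{almost-eq}
\|u_i^*u_i-1\|_p\to0,\qquad \|(\id\otimes\Delta)u_i-(u_i)_{12}(u_i)_{13}\|_p\to0.
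\end{equation}
By the first relation, $\|u_i\|_p$ and $\|P_i\|$ are eventually bounded. Applying $h$ to the last leg of the second, we get $\|P_i\otimes1-u_i(P_i\otimes1)\|_p\to0$. If a subnet of $(P_i)$ converges to $P$, then $\|(\id\otimes\varphi_i)(P-\pi P)\|_p\to0$ along it. Condition (3) shows that $\pi(g)P=P$ for all $g$, so $P=0$. Hence $P_i\to0$, and the first assertion follows by linearity. Finally, Condition (1) now gives $\|\varphi_i(f)\|_2^2\to\int_G|f|^2$.
\end{proof}

The existence half of our theorem is classical (compare \cite{Turing,Gelander}), and we include its short proof.

\begin{proposition}\label{existence-prop}
If $G_0$ is abelian, then $G$ is approximable by finite groups.
\end{proposition}

\begin{proof}
Given $U$, choose an open neighborhood $V$ of the identity with $V^2\subseteq U$, and a closed normal subgroup $N\subseteq V$ such that $L=G/N$ is a Lie group. The identity component $L_0$ is the image of $G_0$, so it is a torus. The class of the extension $L$ in $H^2(L/L_0,L_0)$ is killed by $r=|L/L_0|$. As $L_0$ is divisible, this class comes from $H^2(L/L_0,L_0[r])$, where $L_0[r]$ is the $r$-torsion subgroup. Thus some finite subgroup $F\subseteq L$ meets every component of $L$.

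For large $m$, the translates of the image of $V$ by the finite group $H=F\,L_0[m]$ cover $L$. Any section $j:H\to G$ of the quotient map then has the two required properties.
\end{proof}

\section{Corepresentations and Fusion Rules}

We now remove the analysis from the problem, by showing that an approximation reproduces any finite part of the fusion rules of $G$ exactly.

\begin{notation}
Fusion categories are taken over $\C$. The Grothendieck ring $K(\Cat)$ of a fusion category $\Cat$ has an involution given by duality, and we let $\tau(x)$ be the coefficient of the unit object in $x$. The simple objects are orthonormal for $\tau(x^*y)$, and $K(\Cat)\otimes\C$ is a finite dimensional C*-algebra with faithful tracial state $\tau$. The category is \emph{weakly integral} if $\FP(\Cat)=\sum_X\FP(X)^2$ is an integer, where $X$ runs over the simple objects and $\FP$ is the Frobenius--Perron dimension.
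\end{notation}

\begin{example}\label{corep-ex}
The corepresentations of a finite quantum group $A$ form a weakly integral fusion category, in which $\FP$ is the usual dimension. Its Grothendieck ring is the $\Z$-span of the characters in $A$, and $\tau$ is the restriction of $h$. A nonzero element $z$ of this ring has $\|z\|_2\geq1$.
\end{example}

\begin{definition}\label{fusion-def}
A compact group $G$ has \emph{approximable fusion rules} if, for every finite set $F\subseteq R(G)$, there are a weakly integral fusion category $\Cat$ and an additive map $\theta:R(G)\to K(\Cat)$, with $\theta(1)=1$, such that for all $x,y\in F$:
\begin{equation}\label{fusion-eq}
\theta(xy)=\theta(x)\theta(y),\qquad\theta(\overline x)=\theta(x)^*,\qquad\tau(\theta(x))=\int_Gx.
\end{equation}
\end{definition}

The link between Definitions (\ref{approx-def}) and (\ref{fusion-def}) is a stability property. For finite groups it is due to Kazhdan \cite{Kazhdan} in operator norm, and to Gowers and Hatami \cite{GH} in mean square. We adapt the usual dilation argument.

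\begin{proposition}\label{stability-prop}
Fix $d\geq1$. Let $(A_i)$ be a net of finite quantum groups, and let $u_i\in M_d\otimes A_i$ satisfy (\ref{almost-eq}) with $p=2$. Then there are corepresentations $v_i\in M_d\otimes A_i$ such that $\|u_i-v_i\|_2\to0$.
\end{proposition}

\begin{proof}
We drop the index $i$, and all limits are taken along the net. Let $\Lambda:A\to L^2(A,h)$ be the canonical map. The regular corepresentation $W\in B(L^2(A,h))\otimes A$ is defined by $W(\Lambda(a)\otimes1)=(\Lambda\otimes\id)\Delta(a)$. Let $U=1\otimes W$, a corepresentation on $\mathcal K=\C^d\otimes L^2(A,h)$. Define $V:\C^d\to\mathcal K$ by $Ve_k=\sum_je_j\otimes\Lambda(u_{jk})$. Then $V^*V=(\id\otimes h)(u^*u)\to1$, and:
\begin{equation}\label{intertwine-eq}
\|U(V\otimes1)-(V\otimes1)u\|_2\to0,
\end{equation}
because this norm equals $\|(\id\otimes\Delta)u-u_{12}u_{13}\|_2$. As $\|u\|_2^2\to d$, we may replace $V$ by the isometry $V(V^*V)^{-1/2}$ without affecting (\ref{intertwine-eq}).

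Let $P=VV^*$. Since $U$ is unitary and $\Tr\otimes h$ is a trace, (\ref{intertwine-eq}) gives:
\[
\|U(P\otimes1)U^*-P\otimes1\|_2^2=2\|((1-P)\otimes1)U(P\otimes1)\|_2^2\to0.
\]
Hence the self-adjoint operator $Q=(\id\otimes h)(U(P\otimes1)U^*)$ tends to $P$ in Hilbert--Schmidt norm, and therefore in operator norm. By invariance of $h$, the operator $Q\otimes1$ commutes with $U$.

Let $q$ be the spectral projection of $Q$ for $(\frac12,\infty)$. Then $\|q-P\|\to0$. So $q$ eventually has rank $d$, and $V'=qV(V^*qV)^{-1/2}$ is an isometry onto its range with $\|V'-V\|\to0$. As $q\otimes 1$ commutes with $U$, the matrix $v=(V'^*\otimes1)U(V'\otimes1)$ is a corepresentation. Since $d$ is fixed, $\|v-(V^*\otimes1)U(V\otimes1)\|_2\to0$, and (\ref{intertwine-eq}) gives $\|v-u\|_2\to0$. At indices where this construction is not yet defined, we take $v=1$.
\end{proof}

\begin{theorem}\label{transfer-thm}
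A compact group which has a $2$-approximation has approximable fusion rules.
\end{theorem}

\begin{proof}
Let $(A_i,\varphi_i)$ be a $2$-approximation. For each irreducible unitary representation $\pi$, apply Proposition (\ref{stability-prop}) to $(\id\otimes\varphi_i)\pi$, and send the character of $\pi$ to that of the resulting corepresentation. The trivial character is sent to $1$. This defines additive maps $\theta_i$ from $R(G)$ to the ring of Example (\ref{corep-ex}). For each $x\in R(G)$, the norms $\|\theta_i(x)\|_\infty$ are bounded and $\|\theta_i(x)-\varphi_i(x)\|_2\to0$.

Let $z_i=\theta_i(xy)-\theta_i(x)\theta_i(y)$. Condition (1) and the Cauchy--Schwarz inequality give $\|z_i\|_1\to0$, so $\|z_i\|_2^2\leq\|z_i\|_\infty\|z_i\|_1\to0$. By Example (\ref{corep-ex}), $z_i$ is eventually zero. Likewise $\theta_i(\overline x)-\theta_i(x)^*$ is eventually zero. Finally, the integers $h(\theta_i(x))$ converge to $\int_Gx$ by Lemma (\ref{haar-lem}). So any finite number of the identities (\ref{fusion-eq}) hold for large $i$.
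\end{proof}

\section{Galois Symmetry}

Weak integrality enters our work only through the next proposition. For Hopf algebras, the rationality on which it depends is the class equation of Kac and Zhu \cite{Zhu}. Burciu \cite{Burciu} has used Galois symmetries of this kind to extend Burnside's vanishing theorem.

\begin{proposition}\label{galois-prop}
Let $\Cat$ be a weakly integral fusion category, and let $x_1,\dots,x_n$ be commuting self-adjoint elements of $K(\Cat)$. Their joint spectral measure $m$ with respect to $\tau$ is carried by finitely many points of $\R^n$ whose coordinates are algebraic integers. It is invariant under the diagonal action of $\mathrm{Gal}(\overline\Q/\Q)$.
\end{proposition}

\begin{proof}
Each $x_j$ acts on $K(\Cat)$ by an integer matrix, which proves the first assertion. We have:
\[
\tau=\sum_E f_E^{-1}\Tr_E,
\]
where $E$ runs over the irreducible representations of $K(\Cat)\otimes\C$ and the $f_E$ are the formal codegrees \cite[Section 2.3]{Ostrik}. We check that they are rational, using three known results.
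\begin{itemize}
\item A weakly integral category has a spherical structure whose dimensions are the Frobenius--Perron dimensions \cite[Propositions 8.23 and 8.24]{ENO}.
\item In a spherical fusion category, $f_E=\dim(\Cat)/\dim(Z_E)$, where $Z_E$ is a simple summand of the object of the Drinfeld center induced from the unit \cite[Theorem 2.13]{Ostrik}. The underlying object of this induction is $\bigoplus_XX\otimes X^*$.
\item In a weakly integral category, every summand of $X\otimes X^*$, for $X$ simple, has integer Frobenius--Perron dimension \cite[Proposition 8.27]{ENO}.
\end{itemize}
Thus $f_E\in\Q$. The mass $m(\{t\})$ is the sum over $E$ of $f_E^{-1}$ times the multiplicity of the joint eigenvalue $t$ in $E$, so it is rational too.

If $P$ is a polynomial with integer coefficients, then $\sum_tm(\{t\})P(t)=\tau(P(x_1,\dots,x_n))$ is an integer. Applying $\sigma\in\mathrm{Gal}(\overline\Q/\Q)$ shows that $\sum_tm(\{t\})P(\sigma t)$ is the same integer. A finitely supported measure on $\C^n$ is determined by the integrals of these polynomials, so $m$ is invariant under $\sigma$.
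\end{proof}

\begin{definition}
For an algebraic integer $\alpha$, let $[\alpha]$ be the uniform probability measure on its conjugates. A probability measure on $\C$ is \emph{arithmetic} if it is a finite convex combination of measures of this form.
\end{definition}

\begin{notation}
We write $\lambda$ for the uniform probability measure on the unit circle. The Weil height of an algebraic integer $\alpha$ is $\hgt(\alpha)=\int\log^+|z|\,d[\alpha](z)$.
\end{notation}

By Kronecker's theorem, a nonzero algebraic integer of height zero is a root of unity. We also need the following case of Bilu's theorem.

\begin{theorem}[\cite{Bilu}]\label{bilu-thm}
If $(\alpha_k)$ is a sequence of distinct algebraic integers with $\hgt(\alpha_k)\to0$, then $[\alpha_k]$ converges weakly to $\lambda$.
\end{theorem}

We shall use it in an averaged form.

\begin{lemma}\label{bilu-lem}
Let $(\nu_k)$ be a sequence of arithmetic measures which converges weakly to a probability measure $\nu$ on the unit circle, and assume that $\int\log^+|z|\,d\nu_k\to0$. Then:
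\[
\nu=c\lambda+\sum_\zeta\nu(\{\zeta\})\delta_\zeta
\]
for some $c\geq0$, where $\zeta$ runs over the roots of unity.
\end{lemma}

\begin{proof}
After passing to a subsequence, we may assume that $\nu_k(\{\zeta\})$ has a limit $a(\zeta)$ for every root of unity $\zeta$. Let $c=1-\sum_\zeta a(\zeta)\geq0$. Note that $\nu_k(\{0\})\to0$.

Fix a bounded continuous function $F$ on $\C$ and $\varepsilon>0$. Let $Z_r$ be the set of $r!$-th roots of unity. We claim that, for all large $r$, every nonzero algebraic integer $\alpha\notin Z_r$ with $\hgt(\alpha)<1/r$ satisfies:
\begin{equation}\label{bilu-eq}
\left|\int F\,d[\alpha]-\int F\,d\lambda\right|\leq\varepsilon.
\end{equation}
Otherwise there would be counterexamples $\alpha_r$ for infinitely many $r$. By Kronecker's theorem no value could occur infinitely often among them, and Theorem (\ref{bilu-thm}) would be contradicted.

Fix such an $r$. The orbits of height at least $1/r$ have total $\nu_k$-mass at most $r\int\log^+|z|\,d\nu_k$, which tends to zero. We apply (\ref{bilu-eq}) to all other orbits outside $Z_r\cup\{0\}$, and let $k\to\infty$:
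\[
\left|\int F\,d\nu-\sum_{\zeta\in Z_r}a(\zeta)F(\zeta)-\Big(1-\sum_{\zeta\in Z_r}a(\zeta)\Big)\int F\,d\lambda\right|\leq\varepsilon.
\]
Letting $r\to\infty$ and then $\varepsilon\to0$ gives $\nu=c\lambda+\sum_\zeta a(\zeta)\delta_\zeta$. As $\lambda$ has no atoms, $a(\zeta)=\nu(\{\zeta\})$.
\end{proof}

\section{The Identity Component}

We can now determine which compact groups are limits of finite quantum groups.

\begin{theorem}\label{main}
For a compact group $G$, the following are equivalent:
\begin{enumerate}
\item the identity component $G_0$ is abelian,
\item $G$ is approximable by finite groups,
\item $G$ has an $\infty$-approximation by finite quantum groups,
\item $G$ has a $2$-approximation by finite quantum groups,
\item $G$ has approximable fusion rules.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications from (1) down to (5) are Proposition (\ref{existence-prop}), Example (\ref{turing-ex}), Lemma (\ref{haar-lem}) and Theorem (\ref{transfer-thm}), in this order. Suppose that (5) holds and that $G_0$ is not abelian. We shall reach a contradiction through three claims.

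By the Peter--Weyl theorem, some finite dimensional representation of $G$ is nontrivial on a commutator of elements of $G_0$. Its image $L$ is a compact Lie group with nonabelian identity component. The inclusion $R(L)\subseteq R(G)$ preserves integrals, so $L$ also satisfies (5). We may therefore assume that $G$ is a Lie group.

Let $\mathfrak s$ be the derived algebra of the Lie algebra of $G$. It is compact and semisimple, of dimension $n>0$. From now on, $\Ad$ denotes the action of $G$ on $\mathfrak s$ or on its complexification. Define a probability measure $\nu$ on the unit circle by:
\[
\int F\,d\nu=\frac1n\int_G\Tr F(\Ad_g)\,dg.
\]

\emph{We first use the fusion categories to constrain $\nu$.}

\begin{claim}\label{claim-uniform}
There is $c\geq0$ such that $\nu=c\lambda+\sum_\zeta\nu(\{\zeta\})\delta_\zeta$, where $\zeta$ runs over the roots of unity.
\end{claim}

For $1\leq j\leq n$, let $e_j\in R(G)$ be the character of the $j$-th exterior power of $\Ad$. These functions are real. Let $m$ be the law of $(e_1,\dots,e_n)$, a compactly supported measure on $\R^n$.

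For $k\geq1$, apply Definition (\ref{fusion-def}) to the set of monomials of degree at most $k$ in the $e_j$, and call the resulting map $\theta_k$. By (\ref{fusion-eq}), the elements $\theta_k(e_j)$ are self-adjoint and commute. Their joint spectral measure $m_k$ has the same moments as $m$ up to degree $k$. Since $m$ has compact support, it is determined by its moments, and $m_k\to m$ weakly. The second moments of the $m_k$ are bounded, so:
\begin{equation}\label{moment-eq}
\int\Psi\,dm_k\to\int\Psi\,dm
\end{equation}
for every continuous function $\Psi$ of at most linear growth on $\R^n$.

For $t\in\R^n$, let $\rho_t$ be the uniform probability measure on the roots, counted with multiplicity, of:
\[
z^n-t_1z^{n-1}+t_2z^{n-2}-\dots+(-1)^nt_n.
\]
When $t=(e_1(g),\dots,e_n(g))$, this is the characteristic polynomial of $\Ad_g$. Hence $\nu=\int\rho_t\,dm(t)$. Set $\nu_k=\int\rho_t\,dm_k(t)$. If the $t_j$ are algebraic integers, then so are the roots, and a Galois automorphism $\sigma$ carries $\rho_t$ to $\rho_{\sigma t}$. By Proposition (\ref{galois-prop}), each $\nu_k$ is therefore arithmetic.

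The roots depend continuously on $t$ and have modulus at most $1+\max_j|t_j|$. So (\ref{moment-eq}) applies to $\Psi(t)=\int F\,d\rho_t$, both when $F$ is bounded and continuous and when $F=\log^+|\cdot|$. It follows that $\nu_k\to\nu$ weakly and that $\int\log^+|z|\,d\nu_k\to0$. The claim now follows from Lemma (\ref{bilu-lem}).

\bigskip
\emph{We next compute the atoms of $\nu$, one component of $G$ at a time.}

Fix a maximal abelian subalgebra $\mathfrak t\subseteq\mathfrak s$ and a system of positive roots. Let $N$ be the subgroup of those $w\in G$ for which $\Ad_w$ preserves both.

Every automorphism of a complex semisimple Lie algebra preserves a Borel subalgebra \cite[Theorem 7.2]{Steinberg}. A Borel subalgebra of $\mathfrak s_\C$ meets $\mathfrak s$ in a maximal abelian subalgebra and determines a positive system for it, and all such pairs are conjugate under $G_0$. Thus every element of $G$ is conjugate under $G_0$ to an element of $N$. In particular, $N$ meets every component of $G$.

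Since the Weyl group acts freely on the positive systems, $N\cap G_0$ acts trivially on $\mathfrak t$. So $w\mapsto\Ad_w|_{\mathfrak t}$ defines a representation $\beta$ of the finite group $G/G_0$ on $\mathfrak t$.

\begin{claim}\label{claim-atoms}
Let $\Omega$ be a component of $G$ and $\zeta$ a root of unity. For almost every $g\in\Omega$, the multiplicity of $\zeta$ as an eigenvalue of $\Ad_g$ equals its multiplicity $b$ as an eigenvalue of $\beta(\Omega)$.
\end{claim}

Each $g\in\Omega$ is conjugate to an element of $N\cap\Omega$, so the multiplicity is at least $b$ everywhere on $\Omega$. Fix $w\in N\cap\Omega$, and let $T=\exp\mathfrak t$. For $t\in T$, the operator $\Ad_{tw}$ acts on $\mathfrak t$ by $\beta(\Omega)$ and permutes the root spaces in the same way as $\Ad_w$. On the sum of the root spaces in one orbit $O$, its characteristic polynomial is:
\[
z^{|O|}-c_O\,\xi_O(t).
\]
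Here $c_O\neq0$ is a constant and $\xi_O$ is the product of the roots in $O$, seen as characters of $T$. The roots in $O$ all have the same sign, so $\xi_O$ is nontrivial. Hence we can choose $t$ so that $\zeta$ is a root of none of these polynomials, and the multiplicity at $tw$ is then exactly $b$.

Consequently, the $b$-th derivative of $z\mapsto\det(z-\Ad_g)$ at $\zeta$ is a real analytic function of $g\in\Omega$ which is not identically zero. As $\Omega$ is connected, it vanishes only on a null set. This proves the claim.

\bigskip
\emph{It remains to compare first moments.}

\begin{claim}\label{claim-moment}
We have $\int z\,d\nu=0$, while $\sum_\zeta\zeta\,\nu(\{\zeta\})\geq1/n$.
\end{claim}

The first integral is $\frac1n$ times the dimension of the space of $G$-fixed vectors in $\mathfrak s$. This space is zero, because $\mathfrak s$ has trivial center. On the other hand, the eigenvalues of each $\beta(\Omega)$ are roots of unity, so Claim (\ref{claim-atoms}) gives:
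\[
\sum_\zeta\zeta\,\nu(\{\zeta\})=\frac1{n|G/G_0|}\sum_{\Omega}\Tr\beta(\Omega)=\frac1n\dim\mathfrak t^{\beta}.
\]
The sum of the positive coroots defines a nonzero vector of $\mathfrak t$ fixed by $\beta$. This proves the claim.

Since $\int z\,d\lambda=0$, Claims (\ref{claim-uniform}) and (\ref{claim-moment}) contradict each other. Thus (5) implies (1).
\end{proof}

\begin{corollary}
A compact connected group has an approximation by finite quantum groups if and only if it is abelian. In particular, $SU(n)$ has none for any $n\geq2$.
\end{corollary}

\begin{remark}
Weak integrality cannot be dropped from Definition (\ref{fusion-def}). Send the irreducible representations of $SU(2)$ of dimension at most $k+1$ to the simple objects of the Verlinde category of level $k$, and send the others to zero. This map satisfies (\ref{fusion-eq}) on any given finite set once $k$ is large.
\end{remark}

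\section{Uniform Obstructions and Fuzzy Spheres}

For a given group, Theorem (\ref{main}) says that some finite part of the fusion rules cannot be reproduced. We now show that, for the basic families of connected groups, a bounded number of moments suffices.

We use Siegel's theorem \cite{Siegel} that the conjugates of a totally positive algebraic integer other than $1$ have mean at least $\frac32$. The next lemma is Thompson's argument on zeros of characters \cite[Problem 3.15]{Isaacs}, which Proposition (\ref{galois-prop}) makes available in our setting.

\begin{lemma}\label{thompson-lem}
Let $\Cat$ be a weakly integral fusion category, and let $x\in K(\Cat)$ satisfy $\tau(xx^*)=1$. The spectral measure $\mu$ of $xx^*$ satisfies $3\mu(\{0\})+\mu(\{1\})\geq1$.
\end{lemma}

\begin{proof}
The measure $\mu$ is arithmetic and is carried by $[0,\infty)$. By Siegel's theorem:
\[
1=\int y\,d\mu(y)\geq\mu(\{1\})+\tfrac32\big(1-\mu(\{0\})-\mu(\{1\})\big),
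\]
which is the stated inequality.
\end{proof}

\begin{theorem}\label{design-thm}
Let $n\geq3$ and $M_k(n)=\int_{U(n)}|\Tr g|^{2k}\,dg$. No weakly integral fusion category contains an object $X$ such that:
\[
\dim\operatorname{Hom}\big(1,(X\otimes X^*)^{\otimes k}\big)=M_k(n)\quad\text{for }k=1,\dots,8.
\]
\end{theorem}

\begin{proof}
Suppose that $X$ exists, and let $\mu$ be the spectral measure of $XX^*$. Its $k$-th moment is $M_k(n)$ for $k\leq8$. Let $Q(y)=y^4-20y^3+120y^2-232y+84$. Then $Q(0)^2=7056\geq3\cdot2209$ and $Q(1)^2=2209$. Lemma (\ref{thompson-lem}) thus gives $\int Q^2\,d\mu\geq2209$. On the other hand:
\begin{multline*}
Q(y)^2=y^8-40y^7+640y^6-5264y^5+23848y^4\\-59040y^3+73984y^2-38976y+7056.
\end{multline*}
By Schur--Weyl duality, $M_k(n)$ is the sum of the squared dimensions of the irreducible representations of $S_k$ whose diagrams have at most $n$ rows. So $M_k(n)=k!$ for $k\leq3$, and the remaining values are as follows:
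\[
\begin{array}{c|rrrrr|r}
n&M_4&M_5&M_6&M_7&M_8&\int Q^2\,d\mu\\\hline
3&23&103&513&2761&15767&1767\\
4&24&119&694&4582&33324&1948\\
5&24&120&719&5003&39429&1949\\
6&24&120&720&5039&40270&1990\\
7&24&120&720&5040&40319&1999\\
\geq8&24&120&720&5040&40320&2000
\end{array}
\]
In every case the integral is less than $2209$, a contradiction.
\end{proof}

A finite subgroup of $U(n)$ is a unitary $8$-design precisely when its defining representation has the moments in Theorem (\ref{design-thm}). So there is no such subgroup for $n\geq3$. The next result covers all the simple Lie algebras at once, although we do not compute its constant.

\begin{theorem}\label{uniform-thm}
There is an absolute constant $t$ with the following property. Let $G$ be a compact connected Lie group with simple Lie algebra, and let $\chi$ be its adjoint character. If $\Cat$ is a weakly integral fusion category, then no self-adjoint $x\in K(\Cat)$ satisfies $\tau(x^k)=\int_G\chi^k$ for all $k\leq t$.
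\end{theorem}

\begin{proof}
Otherwise there is a counterexample $(G_t,x_t)$ for every $t\geq2$. The law of $\chi$ depends only on the Lie algebra. After passing to a subsequence, either this Lie algebra is constant, or it belongs to one classical family and its rank tends to infinity.

In the first case the law of $\chi$ has compact support. It has no atoms, since $\chi$ is a nonconstant analytic function on a connected manifold.

In the second case $\chi(g)$ is $|\Tr g|^2-1$ on $SU(n)$, and is $\frac12((\Tr g)^2\mp\Tr g^2)$ on $SO(n)$ and $Sp(n)$ respectively. By \cite{DS}, as $n\to\infty$, the trace on $SU(n)$ converges in moments to a standard complex Gaussian $Z$. In the other two families, $(\Tr g,\Tr g^2)$ converges in moments to $(Z_1,\sqrt2Z_2\pm1)$, where $Z_1,Z_2$ are independent standard real Gaussians. So $\chi$ converges in moments to $|Z|^2-1$ or to $\frac12(Z_1^2-1)+Z_2/\sqrt2$.

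In all cases, the moments of $x_t$ converge to those of a law which has no atoms and has a finite exponential moment. Such a law is determined by its moments, so the spectral measures of the $x_t$ converge weakly to it. The mass which they give to $\{-1,0,1\}$ thus tends to zero. But $\tau(x_t^2)=1$ because the adjoint representation is irreducible, and Lemma (\ref{thompson-lem}) shows that this mass is at least $\frac13$.
\end{proof}

We end by returning to the example with which we started. An \emph{action} of a finite quantum group $A$ on a unital C*-algebra $B$ is an injective unital *-homomorphism $\alpha:B\to B\otimes A$ with $(\alpha\otimes\id)\alpha=(\id\otimes\Delta)\alpha$. It is \emph{ergodic} if its fixed points are the scalars. In that case $(\id\otimes h)\alpha=\omega(\cdot)1$ for a state $\omega$ of $B$, and $(\omega\otimes h)\alpha=\omega$.

\begin{theorem}\label{sphere-thm}
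Let $n\geq2$, and let $\sigma$ be the uniform measure on the sphere $S^{n-1}$. For each $i\geq1$, suppose that we are given an ergodic action $\alpha_i$ of a finite quantum group $A_i$ on $B_i$, self-adjoint elements $x_1,\dots,x_n\in B_i$, and a corepresentation $u\in M_n\otimes A_i$ with self-adjoint entries, such that:
\[
\alpha_i(x_j)=\sum_kx_k\otimes u_{kj}.
\]
If $\omega_i(P(x_1,\dots,x_n))\to\int P\,d\sigma$ for every noncommutative polynomial $P$, then $n=2$.
\end{theorem}

\begin{proof}
We first show that the entries of $u$ asymptotically commute, by an approximate form of the quadratic independence argument of \cite{EGMW}. Fix $j,j'$ and let $b_{kl}=u_{kj}u_{lj'}-u_{kj'}u_{lj}$. Then:
\[
\alpha_i([x_j,x_{j'}])=\sum_{k,l}x_kx_l\otimes b_{kl}.
\]
The $L^2$-norm of this element for $\omega_i\otimes h$ is that of $[x_j,x_{j'}]$ for $\omega_i$, which tends to zero. We have $\|b_{kl}\|_\infty\leq2$, and the Gram matrix of the $x_kx_l$ converges to that of the functions $\xi_k\xi_l$ in $L^2(\sigma)$. For $k\leq l$ these functions are linearly independent. Hence $\|b_{kl}+b_{lk}\|_2\to0$.

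Write $c(k,l;j,j')=[u_{kj},u_{lj'}]$. Then $b_{kl}+b_{lk}=c(k,l;j,j')+c(l,k;j,j')$, so $c$ is asymptotically antisymmetric in its first pair of indices. The antipode is isometric for $\|\cdot\|_2$ and sends $c(k,l;j,j')$ to $-c(j,j';k,l)$. So the same holds for the second pair. Thus $\|c(l,k;j',j)-c(k,l;j,j')\|_2\to0$. By definition these two commutators are opposite, and therefore both tend to zero.

Pass to a subsequence along which $h(P(u))$ converges for every noncommutative polynomial $P$ in $n^2$ variables. The entries of $u$ are self-adjoint contractions which satisfy the orthogonality relations and asymptotically commute. So the limit is given by a probability measure $\kappa$ on $O(n)$. The identity $(h\otimes h)\Delta=h$ gives $\kappa*\kappa=\kappa$. By the Kawada--It\^o theorem \cite{KI}, $\kappa$ is then the Haar measure of a closed subgroup $L\subseteq O(n)$. In particular, $\|P(u)\|_2\to\|P\|_{L^2(L)}$, and the analogous statement holds for tensor products of polynomials and $L\times L$.

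Restriction maps the noncommutative polynomials onto $\Pol(L)$. Choose a unital *-preserving linear section $s$, and set $\varphi_i(f)=s(f)(u)$. The errors in Conditions (1) and (2) of Definition (\ref{approx-def}) are values at $u$ of fixed polynomials which vanish on $L$ and on $L\times L$ respectively. Moreover $\|\varphi_i(f)\|_2\to\|f\|_{L^2(L)}$. So $(A_i,\varphi_i)$ is a $2$-approximation of $L$, and $L_0$ is a torus by Theorem (\ref{main}).

Finally, let $P$ be a polynomial in $n$ variables. We can write $\alpha_i(P(x))=\sum_ww(x)\otimes P_w(u)$, a finite sum over monomials $w$, with polynomials $P_w$ which do not depend on $i$. Ergodicity gives:
\[
\sum_wh(P_w(u))\,w(x)=\omega_i(P(x))1.
\]
Take the $L^2$-norm of the difference of the two sides and pass to the limit. We find that $\int_LP(\xi g)\,dg=\int P\,d\sigma$ for almost every, and hence every, row vector $\xi\in S^{n-1}$. So $L$ acts transitively on $S^{n-1}$. Since the sphere is connected, the torus $L_0$ acts transitively as well. Thus $S^{n-1}$ is a torus, and $n=2$.
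\end{proof}

\begin{remark}
Regular polygons with their rotation groups show that the case $n=2$ occurs. For $n=3$, the normalized spin matrices satisfy all the hypotheses of Theorem (\ref{sphere-thm}) if $C(SO(3))$ is allowed in place of $A_i$. So the finiteness of the quantum group is exactly what fails for the fuzzy sphere.
\end{remark}

\end{document}
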